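\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[The Brezis--Nirenberg problem for stable processes]
{The Brezis--Nirenberg problem for stable processes in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stable process can be forced to reach the boundary of a ball continuously by means of a harmonic function which blows up at the boundary. We use this function to solve the Brezis--Nirenberg problem for the fractional Laplacian in a ball, for every index $\alpha\in(0,2)$ and every dimension $d>\alpha$. Positive solutions are unique, and they exist precisely for $\lambda_*<\lambda<\lambda_1$. In the critical dimensions $d<2\alpha$ the threshold $\lambda_*$ is the root of an equation involving the killing time of the conditioned process.
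\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\xi$ be the isotropic $\alpha$-stable L\'evy process in $\R^d$, with $\alpha\in(0,2)$ and $d>\alpha$, killed when it leaves the unit ball $B$. Put $s=\alpha/2$, so that the generator is $-\Ds$, and let $\lambda_1$ be the first Dirichlet eigenvalue of $\Ds$ in $B$. Our subject is the problem
\begin{equation}\label{BN}
\Ds u=\lambda u+u^p\ \text{ and }\ u>0\ \text{ in }B,\qquad u=0\ \text{ in }\R^d\setminus B,
\end{equation}
where $1<p\le p_*:=(d+\alpha)/(d-\alpha)$. The case of main interest is the critical one, $p=p_*$.

For the Laplacian and $p=p_*$ the picture is complete. Brezis and Nirenberg \cite{BN} proved that a solution exists exactly for $0<\lambda<\lambda_1$ if $d\ge4$, and exactly for $\lambda_1/4<\lambda<\lambda_1$ if $d=3$. Uniqueness is due to Kwong and Li \cite{KL}, Zhang \cite{Zh} and Srikanth \cite{Sr}, see also Adimurthi and Yadava \cite{AY}. Both the uniqueness and the sharp non-existence for $d=3$ rest on the ordinary differential equation for radial solutions.\smallskip

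For $\alpha<2$ there is no such equation and less is known. Let $p=p_*$. There is no solution for $\lambda\le0$, see Fall and Weth \cite{FW0} and Ros-Oton and Serra \cite{RS2}. If $d\ge2\alpha$, Servadei and Valdinoci \cite{SV} obtained a solution for each $\lambda\in(0,\lambda_1)$. If $d<2\alpha$, De Nitti and K\"onig \cite{DK} characterised the threshold for \emph{least energy} solutions through the Robin function. This does not exclude solutions of higher energy below that threshold.

The uniqueness results known to us concern $p<p_*$. Dieb et al.\ \cite{DIS} treat asymptotic ranges of the parameters. Fall and Weth treat $d=1$ with $\lambda=0$, or with $p=2$ and $\lambda<0$, in \cite{FW1}, and solutions of Morse index one with $\lambda\le0$ in \cite{FW2}. De Marchis et al.\ \cite{DMIS} give a recent account, and describe the extension of the classical uniqueness theorems to all $s\in(0,1)$ as an open problem.\smallskip

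We determine the exact number of solutions of the critical problem for all $\alpha$, $d$ and $\lambda$. The starting point is an idea of D\"oring and Wei{\ss}mann \cite{DW}. For a stable process killed in an interval, they send the pole of the Green function to the boundary and renormalise. The limit is a harmonic function with a pole at the boundary. It is also the density of the point of closest reach, and its $h$-transform is absorbed continuously. Inside the ball the same procedure gives
\begin{equation}\label{h}
h(x)=\vr(x)^{s-1},\qquad \vr(x):=1-|x|^2,\qquad x\in B.
\end{equation}
For $d=1$ this is a multiple of the Kelvin transform of the function $v_1+v_{-1}$ of \cite{DW} in the symmetric case. The function $h$ itself goes back to Hmissi \cite{Hm}, see also Bogdan \cite{Bo}, and the conditioning was carried over to spheres by Kyprianou et al.\ \cite{KPS}.

We use $h$ three times. A positivity property of the potential of the $h$-transformed process shows that all solutions lie on one curve. A comparison function with the same pole as $-h$ shows that this curve never turns. Finally, the killing time of the $h$-transformed process locates the end of the curve.\smallskip

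We now fix the notation and collect the known results that will be used.\smallskip

\textbf{Stable processes:} Under $\mP^x$ the process $\xi$ starts at $x$ and has characteristic exponent $|\cdot|^\alpha$. Its L\'evy density is $C_{d,\alpha}|x|^{-d-\alpha}$ and its Dirichlet form is
$$\cE(v,w)=\frac{C_{d,\alpha}}2\iint\frac{(v(x)-v(y))(w(x)-w(y))}{|x-y|^{d+\alpha}}\dd x\dd y .$$
Let $\cH=\{v\in H^s(\R^d):v=0\text{ outside }B\}$. Functions on $B$ are extended by zero, and radial functions are also regarded as functions of $r=|x|$. We write $B_R$ for the centred ball of radius $R$, $Dv=x\cdot\nabla v$, and $\ip{\cdot}{\cdot}$, $\|\cdot\|$ for the pairing and the norm of $L^2(B)$. The first eigenfunction $\varphi_1$ is normalised by $\varphi_1(0)=1$.\smallskip

\textbf{The killed process and its $h$-transform:} By Blumenthal et al.\ \cite{BGR} the Green function of $B$ is
\begin{equation}\label{BGR}
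G(x,y)=\frac{c_0}2\,\vr(x)^s\vr(y)^s\int_0^1\frac{\tau^{s-1}\dd\tau}{\big(|x-y|^2+\tau\vr(x)\vr(y)\big)^{d/2}},
\end{equation}
where $c_0=2^{1-\alpha}\pi^{-d/2}\Gamma(d/2)\Gamma(s)^{-2}$. In particular $G(x,y)\le C|x-y|^{\alpha-d}$, and $G(x,0)$ is comparable to $|x|^{\alpha-d}$ near $0$. The integral operator is also denoted by $G$. For $g\in L^1(B)$ we have $\Ds Gg=g$ in $B$ in the sense of distributions, and for bounded $g$ the function $Gg$ is the weak solution in $\cH$.

The function $h$ is excessive for the killed process and $\Ds h=0$ in $B$, see \cite{Hm,Bo}. With $T$ the exit time from $B$, the $h$-transform and its killing time $\zeta$ are given by
\begin{equation}\label{htrafo}
\mP^x_h(A,\,t<\zeta)=\mE^x\Big[\mathbf 1_A\mathbf 1_{\{t<T\}}\frac{h(\xi_t)}{h(x)}\Big],\qquad A\in\sigma(\xi_{t'}:t'\le t).
\end{equation}

\textbf{Solutions:} A solution of \eqref{BN} is a weak solution $u\in\cH$. We rely on the following facts.
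\begin{itemize}
\item[(F1)] Non-negative weak solutions of the equation in \eqref{BN} are bounded \cite[Proposition 2.2]{BCSS}. Hence they are continuous and satisfy $u=G(\lambda u+u^p)$. Solutions of \eqref{BN}, and also $\varphi_1$, are radial and decreasing \cite[Corollary 1.2]{JW}.
\item[(F2)] Let $\Ds v=g$ in $B$ and $N(v)=\sup_B|v|+\int_{\R^d}|v|(1+|x|)^{-d-\alpha}\dd x$. By \cite[Corollaries 2.4 and 2.5]{RS1} and mollification,
\begin{align*}
\|v\|_{C^\beta(B_{1/4})}&\le C\big(N(v)+\|g\|_{L^\infty(B)}\big),\\
\|v\|_{C^{\beta+\alpha}(B_{1/4})}&\le C\big(N(v)+\|v\|_{C^\beta(B)}+\|g\|_{C^\beta(B)}\big).
\end{align*}
The first bound holds for $0<\beta<\alpha$, the second for $\beta>0$ with $\beta,\beta+\alpha\notin\mathbb N$.
\item[(F3)] For bounded radial $V$, let $\sigma_1(V)<\sigma_2(V)\le\dots$ be the eigenvalues of $\Ds-V$ on the radial functions in $\cH$. The eigenfunctions are bounded and continuous. The eigenvalue $\sigma_1(V)$ is the lowest one on all of $\cH$, it is simple there, and no other eigenvalue has a positive eigenfunction. If $V$ is also non-increasing and locally H\"older continuous, then $\sigma_2(V)$ has an eigenfunction which is positive on $[0,r_0)$ and negative on $(r_0,1)$ for some $r_0\in(0,1)$ \cite[Theorem 1.1]{FW2}.
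\item[(F4)] Schwarz symmetrisation does not increase $\cE(v,v)$ \cite[Theorem 9.2]{AL}.
\end{itemize}

\begin{remark}
Sign conventions differ. In \cite{FW1,FW2} the linear term is written on the left-hand side, so their assumption $\lambda\ge0$ is our $\lambda\le0$. The Brezis--Nirenberg range is $\lambda>0$ in the notation of \eqref{BN}.
\end{remark}

\section{Main results}

The results come in three parts. The first is linear and concerns solutions with the same pole as $h$. The second is the uniqueness theorem, and the third identifies the values of $\lambda$ for which a solution exists.

\subsection{Harmonic functions and singular solutions}

Let $\bar G(r,q)$ be the mean of $G(x,y)$ over $|y|=q$, where $|x|=r$. Put $h_t=h(\cdot/t)$, which vanishes outside $B_t$. The first statement is essentially classical. It contains radial forms of the boundary representation in \cite{Bo} and of the identity in \cite{RS2}.

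\begin{proposition}\label{prop_green}
For distinct $r,q\in[0,1)$,
\begin{equation}\label{reach}
\bar G(r,q)=c_0\int_0^1h_t(r)h_t(q)\,t^{\alpha-d-1}\dd t .
\end{equation}
In particular $\bar G(r,q)/\vr(q)^s\to c_0h(r)/\alpha$ as $q\nearrow1$. If $g\in C(\bar B)$ is radial, then
\begin{equation}\label{bdry}
\lim_{r\nearrow1}\frac{Gg(r)}{\vr(r)^s}=\frac{c_0}\alpha\ip hg .
\end{equation}
If moreover $g,Gg\in C^1(B)$ and $|\nabla g|\le Ch$, then
\begin{equation}\label{dil}
DGg=GDg+\alpha Gg-c_0\ip hg\,h .
\end{equation}
\end{proposition}

By scaling, the part $t<R$ of the integral in \eqref{reach} is the corresponding kernel of $B_R$. So $t$ is the furthest reach of the path, and $h$ describes how the Green function changes when the ball grows.

Let $\cS_\beta$ be the class of radial $v\in C^\infty(B)$ with $|\nabla^kv|\le C_k\vr^{\beta-k}$ for all $k\ge0$. Let $Y$ be the Banach space of radial $y\in C(B)$ with finite norm $\sup_B|y|/h$. For $V,j\in\cS_0$ and $\kappa\in\R$, we call $y\in Y$ a singular solution if
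\begin{equation}\label{sing}
y=G(Vy+j)+\kappa h .
\end{equation}
The next result replaces uniqueness for the initial value problem at the origin.

\begin{proposition}\label{prop_origin}
Let $V\in\cS_0$ be strictly positive and non-increasing, and let $y\in Y$ satisfy $y=G(Vy)+\kappa h$. If $y(0)=0$, then $y=0$ and $\kappa=0$.
\end{proposition}

For bounded solutions on $\R^d$ which vanish at infinity, the analogous statement is due to Frank et al.\ \cite{FLS}, who use a monotonicity formula of Cabr\'e and Sire \cite{CS}. We keep their device of multiplying by a radial derivative. To accommodate the pole, we apply it to $y/h$ and the $h$-transformed process.

\subsection{Uniqueness}

Two questions have to be answered:
\begin{itemize}
\item Is every solution connected to the bifurcation point $(\lambda_1,0)$?
\item Can the branch which starts there turn back?
\end{itemize}
The first is settled by Proposition \ref{prop_origin}.

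\begin{proposition}\label{prop_curve}
The pairs $(\lambda,u)$ which solve \eqref{BN} with $\lambda>0$ form a single $C^1$ curve $(\lambda(\theta),u_\theta)$, $\theta\in(0,1)$, in $\R\times C(\bar B)$. It is parametrised by
\begin{equation}\label{theta}
\theta=\frac{u(0)^{p-1}}{\lambda+u(0)^{p-1}} .
\end{equation}
Moreover $\lambda(\theta)<\lambda_1$, and $(\lambda(\theta),u_\theta)\to(\lambda_1,0)$ as $\theta\searrow0$.
\end{proposition}

At a turning point the linearised equation has a solution $w\neq0$. For the Laplacian this can be excluded by combining Pohozaev identities with a Sturm comparison of $w$ and $u$, compare \cite{Sr,AY}. We follow that outline, but Sturm comparison is not available. Its role is taken by the following property of a singular solution.

\begin{proposition}\label{prop_mono}
Let $u$ solve \eqref{BN} with $\lambda>0$ and put $V=\lambda+u^{p-1}$. There is $y\in Y$ with
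\begin{equation}\label{y}
y=G(Vy+u)-\frac{\|u\|^2}{\ip h{Vu}}\,h .
\end{equation}
The quotient $y/u$ is non-increasing on $[0,1)$ and tends to $-\infty$ at $1$.
\end{proposition}

Together the two propositions give our first main result.

\begin{theorem}\label{thm_unique}
Let $\alpha\in(0,2)$, $d>\alpha$, $1<p\le p_*$ and $\lambda>0$. Then \eqref{BN} has at most one solution $u$. It satisfies
\begin{equation}\label{nondeg}
\sigma_1(\lambda+pu^{p-1})<0<\sigma_2(\lambda+pu^{p-1}),
\end{equation}
so it is non-degenerate and of Morse index one among radial functions. The function $\theta\mapsto\lambda(\theta)$ is strictly decreasing.
\end{theorem}

\subsection{The range of existence}

Now let $p=p_*$. The answer depends on whether $G(\cdot,0)$ is square integrable, that is, on whether $d<2\alpha$. This happens for $d=1$ and $\alpha\in(\frac12,1)$, for $d=2$ and $\alpha\in(1,2)$, and for $d=3$ and $\alpha\in(\frac32,2)$. Define
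$$\Phi(\lambda)=\mE^0_h\big[e^{\lambda\zeta}\big],$$
which will be seen to be finite for $\lambda<\lambda_1$.

\begin{theorem}\label{thm_range}
Let $\alpha\in(0,2)$, $d>\alpha$ and $p=p_*$. Then \eqref{BN} has exactly one solution if $\lambda_*<\lambda<\lambda_1$, and no solution for any other $\lambda\in\R$. Here $\lambda_*=0$ if $d\ge2\alpha$. If $d<2\alpha$, then $\lambda_*$ is the unique root in $(0,\lambda_1)$ of
\begin{equation}\label{threshold}
\Psi(\lambda):=\int_0^1\frac{\Phi(\lambda r^\alpha)^2-1}{r^{1+d-\alpha}}\dd r=\frac1{d-\alpha}.
\end{equation}
\end{theorem}

It is instructive to insert $\alpha=2$ and $d=3$. Then $h=1$ and no conditioning takes place. We get $\Phi(\lambda)=\sqrt\lambda/\sin\sqrt\lambda$ and $\Psi(\lambda)=1-\sqrt\lambda\cot\sqrt\lambda$, so \eqref{threshold} returns the value $\pi^2/4=\lambda_1/4$ of \cite{BN}.

\section{Proofs}

\subsection{Harmonic functions and singular solutions}

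It pays to replace $\tau^{s-1}$ in \eqref{BGR} by a general function. For $\psi\in L^1(0,1)$ and $x\ne y$ put
$$K_\psi(x,y)=\vr(x)\vr(y)\int_0^1\psi(\tau)\,\Theta^{-d/2}\dd\tau,\qquad \Theta=|x-y|^2+\tau\vr(x)\vr(y).$$
Thus $G(x,y)=\frac{c_0}2h(x)h(y)K_{\psi_0}(x,y)$ with $\psi_0(\tau)=\tau^{s-1}$.

\begin{lemma}\label{lem_mean}
If $|x|=r\ne q$, the mean of $K_\psi(x,y)$ over $|y|=q$ is $2k_\psi(r,q)$, where
\begin{equation}\label{k}
k_\psi(r,q)=\int_{r\vee q}^1\psi\Big(\frac{(t^2-r^2)(t^2-q^2)}{t^2\vr(r)\vr(q)}\Big)\,t^{1-d}\dd t .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be the argument of $\psi$ in \eqref{k} and let $t'=rq/t$. Then
$$\tau\vr(r)\vr(q)=t^2+t'^2-r^2-q^2,\qquad \vr(r)\vr(q)\dd\tau=2(t^2-t'^2)\,\frac{\mathrm dt}t .$$
So $\tau$ increases from $0$ to $1$ as $t$ runs from $r\vee q$ to $1$. Writing $x=re$ and $y=q\omega$ with unit vectors $e,\omega$, we have $\Theta=|t'e-t\omega|^2$. The classical Poisson kernel of $B_t$ has mass one, so the mean of $\Theta^{-d/2}$ over $\omega$ is $t^{2-d}/(t^2-t'^2)$. Substituting gives the claim.
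\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_green}]
Formula \eqref{reach} is Lemma \ref{lem_mean} for $\psi=\psi_0$. For radial $g$ it gives
\begin{equation}\label{abel}
Gg(r)=c_0\int_r^1(t^2-r^2)^{s-1}\,\ip h{g(t\,\cdot)}\,t\dd t .
\end{equation}
Both limits follow from $\int_r^1(t^2-r^2)^{s-1}t\dd t=\vr(r)^s/\alpha$. Splitting \eqref{abel} at $t=R<1$ yields
$$Gg(Rr)=R^\alpha G[g(R\,\cdot)](r)+c_0\int_R^1(t^2-R^2r^2)^{s-1}\ip h{g(t\,\cdot)}\,t\dd t .$$
The left derivative at $R=1$ is \eqref{dil}. Dominated convergence applies to the first term, since $|g(x)-g(Rx)|\le C(1-R)h(x)$ and $Gh<\infty$.
\end{proof}

Next we record the estimates which justify the later computations.

\begin{lemma}\label{lem_reg}
\begin{enumerate}
\item[(i)] For $-1<\beta\le0$ we have $G\vr^\beta\le C\vr^{\beta+s}$.
\item[(ii)] Let $u\in C(\bar B)$ be radial and positive in $B$, with $u=G(\lambda u+\nu u^p)$ for some $\lambda>0$, $\nu\ge0$. Then $c\vr^s\le u\le C\vr^s$, $u\in\cS_s$ and $u^{p-1}\in\cS_0$.
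\item[(iii)] A solution $y\in Y$ of \eqref{sing} belongs to $\cS_{s-1}$. It satisfies $\Ds y=Vy+j$ pointwise in $B$, and $y/h\to\kappa$ at the boundary.
\item[(iv)] For $V\in\cS_0$ the map $y\mapsto G(Vy)$ is compact on $Y$. Moreover $G^kh\le C\lambda_1^{-k}h$ for all $k\ge0$, with $C$ independent of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Insert $\ip h{\vr(t\,\cdot)^\beta}\le\ip h1\vr(t)^\beta$ in \eqref{abel}. What remains is a beta integral.

(ii) The two-sided bound follows from \eqref{bdry}. Fix $x\in B$, let $\delta=(1-|x|)/2$ and put $\tilde u(z)=\delta^{-s}u(x+\delta z)$. Uniformly in $x$, the function $\tilde u$ is bounded above and away from zero on $B$, and $\tilde u(z)\le C(1+|z|)^s$ on $\R^d$. Also
$$\Ds\tilde u=\delta^\alpha\big(\lambda\tilde u+\nu\delta^{s(p-1)}\tilde u^p\big)\quad\text{in }B .$$
Repeated use of (F2) on shrinking balls bounds each derivative of $\tilde u$ and of $\tilde u^{p-1}$ at $0$, uniformly in $x$. Scaling back gives the claim.

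(iii) The limit follows from (i). For the rest, argue as in (ii) with $\tilde y(z)=\delta^{1-s}y(x+\delta z)$. The integral of $h$ over any ball of radius $R$ is at most $CR^{d+s-1}$, so $N(\tilde y)$ is bounded uniformly in $x$.

(iv) If $|y|\le h$, then $|G(Vy)|\le C\vr^sh$ by (i). By (F2) these functions are equicontinuous on compact subsets of $B$. This proves compactness. Iterating (i) and applying (ii) to $\varphi_1$, we find $n$ with $G^nh\le C\vr^s\le C'\varphi_1$. Since $G\varphi_1=\varphi_1/\lambda_1$, the last claim follows.
\end{proof}

We now decompose the potential of the $h$-transformed process into resolvents of a diffusion. Behind this is the fact that $\Ds$ on the ball is conjugate to a function of the hyperbolic Laplacian, see Lu and Yang \cite{LY}. What we need can be checked directly. For radial $F$ put
$$\cR_\psi F(r)=\int_0^1k_\psi(r,q)\,\vr(q)^{-2}F(q)\,q^{d-1}\dd q .$$
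Let $p_n(\tau)=\frac1{n!}\frac{\mathrm d^n}{\mathrm d\tau^n}\big(\tau(1-\tau)\big)^n$ be the Legendre polynomials on $[0,1]$. They satisfy $|p_n|\le p_n(0)=1$ and $-(\tau(1-\tau)p_n')'=n(n+1)p_n$.

\begin{lemma}\label{lem_leg}
Let $F\in C(\bar B)$ be radial with $|F|\le C\vr^s$, and let $\phi_n=\cR_{p_n}F$. Then $\phi_n\in C^1[0,1)\cap C^2(0,1)$, $\phi_n'(0)=0$, $|\phi_n|+\vr|\phi_n'|\le C_n\vr^s$ and
\begin{equation}\label{ode}
-\vr^2\Delta\phi_n+4n(n+1)\phi_n=F .
\end{equation}
Consequently
\begin{equation}\label{pos}
-\int_0^1\phi_n'F\dd r=\int_0^1\Big(2r\vr+\frac{d-1}r\vr^2\Big)\phi_n'^2\dd r+2n(n+1)\phi_n(0)^2\ \ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $a=\vr(x)$, $b=\vr(y)$ and $m=1-\tau b$. With derivatives taken in $x$,
$$\Delta\Theta=2dm,\quad |\nabla\Theta|^2=4m\Theta-4\tau(1-\tau)b^2,\quad x\cdot\nabla\Theta=\Theta-ma+(1-2\tau)b .$$
Therefore
\begin{align*}
a\,\Delta\big(a\Theta^{-d/2}\big)&=2d(1-2\tau)ab\,\Theta^{-d/2-1}-d(d+2)\tau(1-\tau)a^2b^2\,\Theta^{-d/2-2}\\
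&=-4\,\partial_\tau\big(\tau(1-\tau)\,\partial_\tau\Theta^{-d/2}\big).
\end{align*}
Two integrations by parts in $\tau$ give $\vr(x)^2\Delta_xK_{p_n}=4n(n+1)K_{p_n}$ for $x\ne y$. By Lemma \ref{lem_mean}, the function $x\mapsto k_{p_n}(|x|,q)$ solves the same equation off the sphere $|x|=q$.

By \eqref{k} this function is continuous across the sphere, and its radial derivative jumps by $-p_n(0)q^{1-d}=-q^{1-d}$. So $-\Delta+4n(n+1)\vr^{-2}$ maps it to $q^{1-d}$ times the surface measure of the sphere. Integrating in $q$ proves \eqref{ode} in the sense of distributions in $B$. The integration is justified by $|k_{p_n}|\le k_1$ and
$$\cR_1|F|(r)=\int_r^1t^{1-d}\int_0^t\vr^{-2}|F|\,q^{d-1}\dd q\dd t\le C\vr(r)^s .$$
The same bound shows that $\phi_n$ is continuous and $O(\vr^s)$. Hence $\Delta\phi_n$ is continuous and $O(\vr^{s-2})$, and one radial integration gives the claims about $\phi_n'$.

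Finally, multiply \eqref{ode} by $-\phi_n'$ and integrate over $(0,1)$ with respect to $\mathrm dr$. The boundary terms at $1$ vanish and \eqref{pos} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_origin}]
Put $f=y/h$ and $F=\vr^\alpha Vf$. By Lemma \ref{lem_reg}(iii) we have $f\in\cS_0$, so $F\in\cS_\alpha$. In particular $F'\in L^1(0,1)$ and $F(0)=F(1)=0$. Since $hVy=\vr^{-2}F$, the equation for $y$ reads
$$f=\kappa+c_1\cR_{\psi_0}F,\qquad c_1=c_0\,|\partial B| .$$
Consider the linear functional $I(\psi)=\int_0^1F'\,\cR_\psi F\dd r$. Because $f(0)=0$ and $\vr^\alpha V$ is non-increasing and vanishes at $1$,
\begin{equation}\label{neg}
c_1I(\psi_0)=\int_0^1(\vr^\alpha Vf)'f\dd r=\frac12\int_0^1(\vr^\alpha V)'f^2\dd r\le0 .
\end{equation}
On the other hand, $I(p_n)=-\int_0^1\phi_n'F\dd r\ge0$ by \eqref{pos}.

For $\eps>0$ let $\psi_\eps(\tau)=(\tau+\eps)^{s-1}$. This function is smooth on $[0,1]$, so its Legendre series $\sum_n\beta_np_n$ converges uniformly. As $s<1$, integration by parts shows that all coefficients are positive:
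$$\beta_n=\frac{2n+1}{n!}\int_0^1(-1)^n\psi_\eps^{(n)}(\tau)\,\tau^n(1-\tau)^n\dd\tau>0 .$$
Since $|I(\psi)|\le C\sup|\psi|$, we obtain $I(\psi_\eps)\ge I(p_0)\int_0^1\psi_\eps\dd\tau$. Now let $\eps\searrow0$. We have $0\le\psi_\eps\le\psi_0$, and $c_1\cR_{\psi_0}|F|=G|Vy|/h$ is bounded. So dominated convergence gives $I(\psi_0)\ge I(p_0)/s$.

Together with \eqref{neg} this forces $I(p_0)=0$. Then $\phi_0'=0$ by \eqref{pos}, and $F=0$ by \eqref{ode}. Thus $y=0$, and hence $\kappa=0$.
\end{proof}

\subsection{The curve of solutions}

Fixing the value at the origin, instead of $\lambda$, removes the lack of compactness of the critical problem.

\begin{proof}[Proof of Proposition \ref{prop_curve}]
Let $X$ be the space of radial functions in $C(\bar B)$ which vanish on $\partial B$. By Lemma \ref{lem_reg}(i) and (F2), $G$ is compact on $X$. Put $f_\theta(U)=(1-\theta)U+\theta|U|^p$. Let $\Sigma$ be the set of $(\theta,\Lambda,U)\in[0,1)\times(0,\infty)\times X$ with $U>0$ in $B$ and
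\begin{equation}\label{norm}
U-\Lambda Gf_\theta(U)=0,\qquad U(0)-1=0 .
\end{equation}
The formulas
$$\lambda=(1-\theta)\Lambda,\qquad u=(\theta\Lambda)^{1/(p-1)}U$$
map $\Sigma\cap\{\theta>0\}$ bijectively onto the solutions of \eqref{BN} with $\lambda>0$, and $\theta$ is recovered by \eqref{theta}. By (F3), the only point of $\Sigma$ with $\theta=0$ is $(0,\lambda_1,\varphi_1)$.\smallskip

\emph{Compactness.} On $\Sigma$ we have $0\le U\le1$ by (F1). Pairing \eqref{norm} with $\varphi_1$ gives $\lambda_1\le\Lambda\le\lambda_1/(1-\theta)$, and the second inequality is strict if $\theta>0$. So $\Sigma\cap\{\theta\le\theta_0\}$ is relatively compact for each $\theta_0<1$. It is also closed, because a non-negative solution of \eqref{norm} is positive in $B$.\smallskip

\emph{Local structure.} The left-hand side of \eqref{norm} is a $C^1$ map into $X\times\R$. Its derivative in $(U,\Lambda)$ is a compact perturbation of the identity. Let $(w,\ell)$ lie in the kernel of this derivative at a point of $\Sigma$. With $W=\Lambda f_\theta'(U)$ this means
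$$w=G(Ww)+\frac\ell\Lambda\,U,\qquad w(0)=0 .$$
By Lemma \ref{lem_reg}(ii) and \eqref{dil}, the function $DU$ lies in $Y$ and
$$DU=G(W\,DU)+\alpha U-c_0bh,\qquad b=\Lambda\ip h{f_\theta(U)}>0 .$$
Hence $y=w-\frac\ell{\alpha\Lambda}DU$ satisfies
$$y=G(Wy)+\frac{c_0b\ell}{\alpha\Lambda}\,h,\qquad y(0)=0 .$$
The potential $W\in\cS_0$ is positive and non-increasing. Proposition \ref{prop_origin} gives $\ell=0$ and $w=0$. So the derivative is invertible, and by the implicit function theorem the solutions of \eqref{norm} near our point form a $C^1$ graph over $\theta$.

These nearby solutions are positive. Indeed $U\ge c\vr^s$ at the given point, and $|Gg|\le C\vr^s\sup|g|$ for bounded $g$.\smallskip

It follows that the number of points of $\Sigma$ above $\theta\in[0,1)$ is finite and locally constant. It equals one at $\theta=0$. Thus $\Sigma$ is a single $C^1$ graph over $[0,1)$, which proves all assertions.
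\end{proof}

\subsection{Uniqueness}

The pole of $y$ makes $y/u$ decreasing near the boundary. We propagate this inwards, level by level. The symmetrisation in Step 1 below is adapted from the treatment of second eigenfunctions in \cite{FW2}.

\begin{proof}[Proof of Proposition \ref{prop_mono}]
Since $u=G(Vu)$ is positive, (F3) shows that the form $Q(v,w)=\cE(v,w)-\ip{Vv}w$ is non-negative on $\cH$, and that $Q(v,v)=0$ only for multiples of $u$.

If $y\in Y$ and $y=G(Vy)$, then $y$ is bounded, by iteration of Lemma \ref{lem_reg}(i). Hence it is a multiple of $u$. By Lemma \ref{lem_reg}(iv), the range of $y\mapsto y-G(Vy)$ therefore has codimension one in $Y$. The range is annihilated by $\ip{Vu}\cdot$, so it equals the kernel of this functional. As
$$\ip{Vu}{Gu+\kappa h}=\|u\|^2+\kappa\ip h{Vu},$$
equation \eqref{y} has a solution.

Put $\chi=y/u$. By Lemma \ref{lem_reg} and \eqref{bdry}, the function $\vr\chi$ belongs to $\cS_0$ and has a finite negative limit at $1$. In particular $\chi\to-\infty$. Taylor's formula between $r$ and $r+\eps(1-r)$ gives $\limsup_{r\nearrow1}\vr\,|(\vr\chi)'|\le C\eps$ for all small $\eps$, so $\vr\,(\vr\chi)'\to0$. Hence
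\begin{equation}\label{near1}
\vr^2\chi'=\vr\,(\vr\chi)'+2r\,\vr\chi<0\quad\text{for $r$ close to }1 .
\end{equation}

Suppose that $\chi$ is not non-increasing. Then the set
$$E=\{r\in[0,1):\chi(r')>\chi(r)\text{ for some }r'\in(r,1)\}$$
is non-empty, and by \eqref{near1} it stays away from $1$. Thus $c=\inf_E\chi$ is finite, and $\chi>c$ somewhere. If $\chi(r)<c$, then $r\notin E$, so $\chi<c$ on $[r,1)$. Therefore $\{\chi\ge c\}=[0,R]$ for some $R\in(0,1)$. The function $z=y-cu$ is smooth in $B$ and satisfies
$$\Ds z=Vz+u\text{ in }B,\qquad z\ge0\text{ on }[0,R],\qquad z<0\text{ on }(R,1).$$
Write $z=z^+-z^-$ and note that $z^+\ne0$.\smallskip

\emph{Step 1: $z^+$ is non-increasing.} For $x\in B_R$ define
$$\eta(x)=-\Ds z^-(x)=C_{d,\alpha}\int z^-(x')\,|x-x'|^{-d-\alpha}\dd x' .$$
This function is non-negative, radial and subharmonic in $B_R$, hence non-decreasing. Let $v$ be a Lipschitz function vanishing outside $B_R$. Since $z^-$ is integrable and Lipschitz near $\bar B_R$, we have $\cE(z^-,v)=-\ip\eta v$ with absolutely convergent integrals. The equation for $z$ gives $Q(z^+,v)=\ip{u-\eta}v$. So the functional $J(v)=\frac12Q(v,v)-\ip{u-\eta}v$ satisfies
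$$J(v)-J(z^+)=\tfrac12\,Q(v-z^+,v-z^+).$$
Take for $v$ the Schwarz symmetrisation of $z^+$, which is again Lipschitz and vanishes outside $B_R$. Both $V$ and $u-\eta$ are non-increasing on $[0,R)$. By (F4) and the Hardy--Littlewood inequality, $J(v)\le J(z^+)$. So $v-z^+$ is a multiple of $u$. It vanishes outside $B_R$, and therefore $v=z^+$.

In particular $\{z>0\}=[0,R_0)$ for some $R_0\in(0,R]$.\smallskip

\emph{Step 2: $z'(R_0)<0$.} Otherwise $z'(R_0)=0$. Then also $z''(R_0)=0$, because $z>0$ to the left of $R_0$ and $z\le0$ to the right. Hence $z^+\in C^{2,1}(\R^d)$ and $\Ds z^+\in C^1(\R^d)$. At $x_0=R_0e_1$ the function $\partial_1z^+$ vanishes to second order, so
$$\partial_1\Ds z^+(x_0)=C_{d,\alpha}\int\frac{-\partial_1z^+(x)}{|x-x_0|^{d+\alpha}}\dd x>0 .$$
The sign holds because $-\partial_1z^+$ is odd in $x_1$, and is non-negative and not identically zero on the half-space $\{x_1>0\}$, which contains $x_0$.

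But $\Ds z^+=Vz+(u-\eta)$ in $B_{R_0}$. Here $(Vz)'(R_0)=0$ and $u-\eta$ is non-increasing. So $\partial_1\Ds z^+(x_0)\le0$, a contradiction.\smallskip

\emph{Step 3.} By Step 2 we have $R_0=R$ and $\chi'<0$ on $[R-\delta,R]$ for some $\delta\in(0,R)$. Since $\chi<c=\chi(R)$ on $(R,1)$, the set $E$ is contained in $[0,R-\delta]$. On this compact interval $\chi>c$, which contradicts the definition of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
Let $u$ be a solution with $\lambda>0$. Put
$$V=\lambda+u^{p-1},\qquad W=\lambda+pu^{p-1},\qquad b_u=\ip h{Vu}>0 .$$
By \eqref{dil},
\begin{equation}\label{Du}
Du=G(W\,Du)+\alpha u-c_0b_uh .
\end{equation}
Pair this with $Vu$, and use $G(Vu)=u$ and $\ip{u^p}{Du}=-\frac d{p+1}\int u^{p+1}$. The result is the Pohozaev identity
\begin{equation}\label{poh}
c_0b_u^2-\alpha\lambda\|u\|^2=\Big(\alpha-d\,\frac{p-1}{p+1}\Big)\int_Bu^{p+1}\dd x\ \ge0,
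\end{equation}
whose right-hand side vanishes for $p=p_*$.

We claim that $\sigma_2(W)\ne0$. Otherwise (F3) provides a continuous $w=G(Ww)$ which is positive on $[0,r_0)$ and negative on $(r_0,1)$. By \eqref{bdry}, $b_w:=\ip h{Ww}\le0$. Symmetry of $G$ gives $\ip{Vu}w=\ip u{Ww}$, that is,
\begin{equation}\label{orth}
\ip{u^p}w=0 .
\end{equation}
Pairing \eqref{Du} with $Ww$ now gives $\alpha\lambda\ip uw=c_0b_ub_w$. Pairing \eqref{y} with $Ww$ and using \eqref{poh}, we find
$$(p-1)\ip{u^{p-1}w}y=\ip uw-\frac{\|u\|^2}{b_u}\,b_w=\frac{b_w}{\alpha\lambda b_u}\big(c_0b_u^2-\alpha\lambda\|u\|^2\big)\le0 .$$
However, with $\chi=y/u$, identity \eqref{orth} shows that
$$\ip{u^{p-1}w}y=\int_Bu^p\,w\,\big(\chi-\chi(r_0)\big)\dd x .$$
By Proposition \ref{prop_mono} the integrand is non-negative, and it is positive near the boundary. This contradiction proves the claim.

Along the curve of Proposition \ref{prop_curve}, the potential $W$ depends continuously on $\theta$ in the supremum norm. As $\theta\searrow0$ it tends to the constant $\lambda_1$, for which $\sigma_2>0$. By the claim, $\sigma_2(W)>0$ for all $\theta\in(0,1)$. Also $\sigma_1(W)<0$, because $\cE(u,u)-\ip{Wu}u=-(p-1)\int u^{p+1}$. This proves \eqref{nondeg}.

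Differentiating $u=G(\lambda u+u^p)$ in $\theta$ gives
\begin{equation}\label{udot}
\dot u=G(W\dot u)+\dot\lambda\,Gu .
\end{equation}
If $\dot\lambda=0$ at some point, then $\dot u=0$ there by \eqref{nondeg}, and differentiating \eqref{theta} gives $1=0$. So $\lambda(\theta)$ is strictly monotone. It is decreasing, since $\lambda(\theta)<\lambda_1=\lambda(0+)$. All solutions lie on the curve, and uniqueness follows.
\end{proof}

\subsection{The range of existence}

From now on $p=p_*$. We first express the killing time through $G$. By \eqref{htrafo} and $h(0)=1$, for $k\ge1$,
$$\frac{\mE_h^0[\zeta^k]}{k!}=\int_0^\infty\frac{t^{k-1}}{(k-1)!}\,\mE^0\big[\mathbf 1_{\{t<T\}}h(\xi_t)\big]\dd t=G^kh(0).$$
Hence
$$\Phi(\lambda)=H_\lambda(0),\qquad H_\lambda:=\sum_{k\ge0}\lambda^kG^kh .$$
By Lemma \ref{lem_reg}(iv) the series converges in $Y$, locally uniformly in $\lambda\in[0,\lambda_1)$.

\begin{lemma}\label{lem_robin}
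Let $d<2\alpha$ and $0\le\lambda<\lambda_1$, and put $g_\lambda=(1-\lambda G)^{-1}G(\cdot,0)\in L^2(B)$. Then
$$\alpha\lambda\|g_\lambda\|^2-c_0\Phi(\lambda)^2=c_0\big((d-\alpha)\Psi(\lambda)-1\big).$$
\end{lemma}

\begin{proof}
Write $\Phi(\lambda)^2=\sum_kA_k\lambda^k$, so that $A_k=\sum_{i+j=k}G^ih(0)\,G^jh(0)$ and $A_0=1$. Because $d<2\alpha$, the iterated kernels $G^{k+1}(x,y)$ are bounded for $k\ge1$. Put $\gamma_k=G^{k+1}(0,0)$.

Let $G_R$ be the Green operator of $B_R$, where $R<1$. By scaling, $G_R^{k+1}(0,0)=R^{\alpha k+\alpha-d}\gamma_k$. By \eqref{reach}, the operator $G-G_R$ acts on radial functions through the kernel $c_0\int_R^1h_t(x)h_t(y)t^{\alpha-d-1}\dd t$. So the identity $G^{k+1}-G_R^{k+1}=\sum_{i+j=k}G^i(G-G_R)G_R^j$ yields
$$\big(1-R^{\alpha k+\alpha-d}\big)\gamma_k=c_0\sum_{i+j=k}\int_R^1G^ih_t(0)\;G_R^jh_t(0)\;t^{\alpha-d-1}\dd t .$$
Here $G_R^jh_t(0)=R^{\alpha j}G^jh_{t/R}(0)$. As $t\to1$ from either side, $h_t\to h$ in $L^1(B)$ and uniformly on $B_{1/2}$. Hence $G^ih_t(0)\to G^ih(0)$. Dividing by $1-R$ and letting $R\nearrow1$, we obtain
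\begin{equation}\label{gamma}
(\alpha k+\alpha-d)\,\gamma_k=c_0A_k,\qquad k\ge1 .
\end{equation}
Since $\lambda\|g_\lambda\|^2=\sum_{k\ge1}k\gamma_k\lambda^k$, it follows that
$$\alpha\lambda\|g_\lambda\|^2-c_0\Phi(\lambda)^2=c_0\Big((d-\alpha)\sum_{k\ge1}\frac{A_k\lambda^k}{\alpha k+\alpha-d}-1\Big).$$
Termwise integration shows that the last sum is $\Psi(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_range}]
There is no solution for $\lambda\le0$ by \cite{FW0,RS2}. Let $\lambda_\infty=\lim_{\theta\nearrow1}\lambda(\theta)\in[0,\lambda_1)$. By Proposition \ref{prop_curve} and Theorem \ref{thm_unique}, there is exactly one solution for $\lambda\in(\lambda_\infty,\lambda_1)$ and none for any other $\lambda$. It remains to identify $\lambda_\infty$.

Let $\theta\ge\frac12$, so that $\lambda=\lambda(\theta)$ stays away from $\lambda_1$. Write $u=u_\theta$ and
$$m=\int_Bu^p\dd x,\qquad \mu=\frac{u^p}m,\qquad v=\frac um=(1-\lambda G)^{-1}G\mu .$$
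Then $\mu$ is a probability density, and $b_u/m=\ip h{\lambda v+\mu}=\ip{H_\lambda}\mu$. So \eqref{poh} becomes
\begin{equation}\label{poh2}
\alpha\lambda\|v\|^2=c_0\ip{H_\lambda}\mu^2 .
\end{equation}
We first show that, if $\lambda_\infty>0$, then as $\theta\nearrow1$,
\begin{equation}\label{conc}
\mu\to0\text{ uniformly outside each }B_r,\qquad \ip{H_\lambda}\mu\to\Phi(\lambda_\infty).
\end{equation}

Put $P=\int u^{p+1}$. Pairing \eqref{udot} with $\lambda u+u^p$ gives
$$\frac{p-1}{p+1}\,\dot P=-\dot\lambda\,\|u\|^2\le C|\dot\lambda|\,P^{2/(p+1)} .$$
Since $\lambda$ is monotone and bounded, $P$ is bounded. So is $\cE(u,u)=\lambda\|u\|^2+P$. Any weak limit point of $u_\theta$ in $\cH$, as $\theta\nearrow1$, is a non-negative weak solution of the equation with parameter $\lambda_\infty$. If it were non-zero, it would be positive by (F1). It would then solve \eqref{BN} at $\lambda_\infty$, which we have excluded. So $u_\theta\to0$ weakly in $\cH$, and $m\to0$ because the embedding of $\cH$ in $L^p(B)$ is compact.

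By Lemma \ref{lem_reg}(iv) and $h\ge1$, we have $G^{k+1}1\le C\lambda_1^{-k}h$. Together with $G1\le C\varphi_1$, this bound improves to $G^{k+1}1\le C\lambda_1^{-k}\varphi_1$. Hence $\int v=\sum_k\lambda^k\ip{G^{k+1}1}\mu\le C$. As $v$ is decreasing, $v(r)\le Cr^{-d}$. Thus $\mu=m^{p-1}v^p$ tends to zero uniformly outside each $B_r$. The second part of \eqref{conc} follows, since $H_\lambda\to H_{\lambda_\infty}$ in $Y$ and $h$ is integrable.\smallskip

\textbf{The case $d\ge2\alpha$:} Suppose that $\lambda_\infty>0$. By \eqref{poh2} and \eqref{conc}, $\|v\|$ stays bounded. But $v\ge G\mu$, and $\liminf G\mu(x)\ge G(x,0)$ for $x\ne0$. Fatou's lemma gives $G(\cdot,0)\in L^2(B)$, which is false. Hence $\lambda_\infty=0$.\smallskip

\textbf{The case $d<2\alpha$:} Now $G(\cdot,y)$ is bounded in $L^{2+\eps}(B)$, uniformly in $y$, for some $\eps>0$. So $y\mapsto G(\cdot,y)$ is a bounded continuous map into $L^2(B)$, and $\|v\|\le C$. Since $H_\lambda\ge1$, identity \eqref{poh2} shows that $\lambda_\infty>0$.

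Therefore \eqref{conc} applies, and $v\to g_{\lambda_\infty}$ in $L^2(B)$. Passing to the limit in \eqref{poh2}, we get
$$\alpha\lambda_\infty\|g_{\lambda_\infty}\|^2=c_0\Phi(\lambda_\infty)^2 .$$
By Lemma \ref{lem_robin}, $\lambda_\infty$ solves \eqref{threshold}. It is the only root in $(0,\lambda_1)$, because $\Psi$ is strictly increasing.
\end{proof}

\begin{remark}
Let $d<2\alpha$. Extending the integral in \eqref{reach} to $t\in(0,\infty)$ gives the Green kernel of $\R^d$, so the regular part of $G$ at $(0,0)$ is $-c_0/(d-\alpha)$. By \eqref{gamma}, the regular part at $(0,0)$ of the Green function of $\Ds-\lambda$ is
$$-\frac{c_0}{d-\alpha}+\sum_{k\ge1}\gamma_k\lambda^k=c_0\Big(\Psi(\lambda)-\frac1{d-\alpha}\Big).$$
Thus $\lambda_*$ is the value at which the Robin function vanishes at the centre. In the ball, a criterion of the kind found in \cite{DK} for least energy solutions therefore governs all positive solutions.
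\end{remark}

\end{document}
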